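# PREHOMOGENEOUS VECTOR SPACES AND CENTRAL VALUES OF QUARTIC ZETA FUNCTIONS

Claude

*Autonomous unpublished manuscript*

**Introduction**

Our ground field is $\mathbb Q$, and our prehomogeneous vector space is

$$G=(\mathrm{GL}(2)\times \mathrm{GL}(3))/\{(t^{-2},t)\},\qquad V=\text{the space of pairs of ternary quadratic forms}.$$

Its rational orbits classify quartic algebras. We use it to determine the mean value of $\zeta_K(\frac12)$ over quartic fields $K$.

For an étale $\mathbb Q$–algebra $K$, let $D_K$ be the absolute value of the discriminant, $K_v=K\otimes\mathbb Q_v$, and $L(s,K)=\zeta_K(s)/\zeta(s)$. For an étale $\mathbb Q_p$–algebra $E$, let $D_E$ be the power of $p$ generating the discriminant, and write the corresponding Euler factor as $L_p(s,E)=\exp\sum_j\lambda_j(E)p^{-js}/j$. Thus $\lambda_1(E)+1$ is the number of primes of degree one. Algebras are counted up to isomorphism. By ERH we mean the Riemann hypothesis for the Dedekind zeta functions of fields of degree at most four.

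An $\mathfrak S_4$–field is a quartic field whose normal closure has group $\mathfrak S_4$. A *family* $\mathfrak F$ is specified by an étale quartic $\mathbb R$–algebra $E_\infty$ and non-empty sets $\Sigma_p$ of étale quartic $\mathbb Q_p$–algebras, with no restriction for almost all $p$. It consists of the $\mathfrak S_4$–fields with $K_\infty\cong E_\infty$ and $K_p\in\Sigma_p$ for all $p$. We attach to it the Euler product

$$A_{\mathfrak F}(s)=\frac1{2|\mathrm{Aut}\,E_\infty|}\prod_p\,(1-p^{-1})(1-p^{-2s})\sum_{E\in\Sigma_p}\frac{L_p(s,E)}{D_E\,|\mathrm{Aut}\,E|}.$$

Wright and Yukie [28] related prehomogeneous vector spaces to field extensions in order to obtain density theorems. Kable and Yukie [15] found further spaces in which the stabilizers are tori, so that a field should be counted with its class number times its regulator. This weight is essentially a value of an $L$–function at $s=1$. Since the work of Davenport and Heilbronn [9] and Bhargava [2], such mean values at $s=1$ have become accessible, because the value is usually close to a short Euler product. At $s=\frac12$ there is no such approximation.

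The mean value at $s=\frac12$ for quadratic fields is due to Jutila [14]. Cubic fields were treated by Shankar, Södergren and Templier [23], whose asymptotic formula requires a subconvex estimate that follows from ERH. For $\mathfrak S_4$–fields there are counts with local conditions and a power saving [11], secondary terms [24], and results on low-lying zeros for test functions of small support [22]. But $L(\frac12,K)$ is a sum of length $D_K^{1/2}$, while [11] controls sums of length about $D_K^{1/24}$. As far as we know, no asymptotic formula for its mean value has been obtained, even under ERH. We prove the following.

**Theorem** *Assume* ERH. *For every family $\mathfrak F$ we have $A_{\mathfrak F}(\frac12)>0$ and*

$$\sum_{K\in\mathfrak F,\ D_K\le X}\zeta_K(\tfrac12)\ \sim\ \tfrac12\,\zeta(\tfrac12)\,A_{\mathfrak F}(\tfrac12)\,X\log X\qquad(X\to\infty).$$

This is the leading term predicted by the recipe of [8]. Proofs of ERH have recently been announced (see [17] and the works cited there). We have not verified them, so we keep ERH as a hypothesis. It is the only one.

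In §1 we collect what we need about orbits and Galois cohomology. The main new point is in §2. We apply two Fourier transforms in succession, one on $V$ and one on a cohomology group, and find that the Euler factor of a quartic algebra reappears with $s$ replaced by $s+4w-2$. In §3 this yields a continuation of $\sum L(s,K)D_K^{-w}$ to a domain which has the point $(\frac12,1)$ on its boundary. In §4 we bound the absolute moment on the critical line. In §5 we reach the boundary point by combining these two results with Liouville's theorem. The idea of closing such a borderline gap by moment bounds under the Riemann hypothesis is due to Soundararajan and Young [26]. We comment on the result in §6.

## §1. Quartic algebras and their cohomology classes

We regard $x=(x_1,x_2)\in V$ as a pair of symmetric matrices, and $V_{\mathbb Z}$ is the lattice of pairs of integral forms. Let $\mathrm{Zero}(x)\subset\mathbb P^2$ be the intersection of the two conics. Let $F_x(v)=4\det(v_1x_1+v_2x_2)$, and let $\Delta(x)$ be its discriminant. Then $\deg\Delta=\dim V=\dim G=12$, and $\Delta(gx)=\chi(g)\Delta(x)$, where $\chi(g)$ is the determinant of $g$ on $V$. For $x\in V^{\rm ss}=\{\Delta\ne0\}$, let $K_x$ be the coordinate ring of $\mathrm{Zero}(x)$.

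We call $x\in V_{\mathbb Z_p}$ *maximal* if $\mathrm{Zero}(x)$ is regular and finite over $\mathbb Z_p$. This depends only on $x$ modulo $p^2$.

**Proposition (1.1)** ([28], [1], [27]) (1) *Let $F$ be a field of characteristic zero. Then $x\mapsto K_x$ identifies $G_F\backslash V^{\rm ss}_F$ with the set of étale quartic $F$–algebras. The stabilizer of $x$ in $G_F$ is $\mathrm{Aut}\,K_x$, and $F_x$ defines the cubic resolvent of $K_x$.*

(2) *For each étale quartic $\mathbb Q_p$–algebra $E$, the maximal $x$ with $K_x\cong E$ form one $G_{\mathbb Z_p}$–orbit. For these, $\mathrm{Zero}(x)=\mathrm{Spec}\,\mathcal O_E$, $|\Delta(x)|_p=D_E^{-1}$, and the stabilizer in $G_{\mathbb Q_p}$ lies in $G_{\mathbb Z_p}$.*

The *type* of $p$ in a quartic field is either "ramified" or one of the five Frobenius classes $\mathcal C\subset\mathfrak S_4$. By *the model* we mean the probability space in which the types of different primes are independent and $\mathcal C$ has probability $\frac{|\mathcal C|}{24}(1+p^{-1}+2p^{-2}+p^{-3})^{-1}$.

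**Theorem (1.2)** (1) ([9], [6], [2]) *There are $O(X^{1+\epsilon})$ étale quartic $\mathbb Q$–algebras with $D_K\le X$.*

(2) ([4, Theorem 2]) *The number of $K\in\mathfrak F$ with $D_K\le X$ is asymptotic to*
$$\frac X{2|\mathrm{Aut}\,E_\infty|}\prod_p(1-p^{-1})\sum_{E\in\Sigma_p}\frac1{D_E|\mathrm{Aut}\,E|}.$$

(3) ([11, Theorem 4.1]) *Prescribe the types of the primes dividing a square-free integer $m$, and let $\beta$ be the probability of this event in the model. The number of non-dihedral quartic fields with these types and $D_K\le X$ is $c\beta X+O(m^{1/2+\epsilon}X^{23/24+\epsilon})$, where $c$ is an absolute constant.*

If $\Sigma_p$ is unrestricted and $q=p^{-s}$, the sum over $E$ in $A_{\mathfrak F}(s)$ equals

$$\frac1{(1-q^2)(1-q^3)(1-q^4)}+\frac{p^{-1}}{(1-q)(1-q^2)}+\frac{p^{-2}}{1-q^2}+\frac{p^{-2}}{1-q}+p^{-3}.$$

Indeed, for $p\ge5$ the five terms correspond to the cycle types of a generator of inertia, and Frobenius permutes the cycles of each length uniformly at random. The mass of each splitting type is given by the same formula at $p=2,3$ (see [3]). Hence the factors of $A_{\mathfrak F}(s)$ are $1+O(p^{-6/5})$ for $\Re s\ge\frac25$. So $A_{\mathfrak F}$ is holomorphic and bounded there, and $A_{\mathfrak F}(\frac12)>0$. We put

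$$R(s)=\zeta(2s)A_{\mathfrak F}(s).$$

Under ERH, Littlewood's bounds [13, §5.7] give

(1.3) $$(s-1)^3L(s,K)\ll_{\epsilon,\eta} D_K^{\eta}(1+|s|)^{3+\eta}\qquad(\Re s\ge\tfrac12+\epsilon)$$

for every $\eta>0$ and every étale $K$ of degree at most four, the left side being holomorphic. If $K$ is a field, then $L(s,K)$ itself is holomorphic there and is $O_{\epsilon,\eta}(D_K^\eta(1+|s|)^\eta)$.

Write $\mathfrak S_4=M\rtimes\mathfrak S_3$ with $M=(\mathbb Z/2)^2$. An étale cubic $F$–algebra $k$ makes $M$ into a Galois module $M_k$. A class $a\in\mathrm H^1(F,M_k)$ is a torsor with four points, so it defines a quartic algebra $K_a$ with resolvent $k$. The torsor has $|\mathrm H^0(F,M_k)|$ rational points if $a=0$, and none otherwise.

Let $F=\mathbb Q$ and $n_k=|\mathrm{Aut}\,k|\,|\mathrm H^0(\mathbb Q,M_k)|\le24$. An algebra $K$ comes from $24/|\mathrm{Aut}\,K|$ homomorphisms from the Galois group to $\mathfrak S_4$, and $k$ from $6/|\mathrm{Aut}\,k|$ homomorphisms to $\mathfrak S_3$. Each cohomology class contains $4/|\mathrm H^0|$ cocycles. Therefore, for any summable function $f$,

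(1.4) $$\sum_K\frac{f(K)}{|\mathrm{Aut}\,K|}=\sum_k\frac1{n_k}\sum_{a\in\mathrm H^1(\mathbb Q,M_k)}f(K_a).$$

A local class is *unramified* if it is trivial on inertia, and $1_{\rm ur}$ denotes the characteristic function of such classes. Let $h_k$ be the number of global classes unramified at every prime. These have $D_{K_a}=D_k$. The group $\mathrm H^1(\mathbb Q_p,M_k)$ has order $|\mathrm H^0(\mathbb Q_p,M_k)|^2\le16$ for odd $p$, and order at most $64$ for $p=2$. So for any finite set $T$ of primes,

(1.5) $$\#\{a\in\mathrm H^1(\mathbb Q,M_k)\text{ unramified at all }p\notin T\}\le4\cdot16^{|T|}h_k.$$

The alternating form on $M$ makes $M_k$ self-dual. Using the Tate pairing, we define for a function $f$ on $\mathrm H^1(\mathbb Q_v,M_k)$

$$f^\vee(b)=|\mathrm H^1(\mathbb Q_v,M_k)|^{-1/2}\sum_af(a)\langle a,b\rangle_v .$$

For $p\nmid2D_k$ we have $1_{\rm ur}^\vee=1_{\rm ur}$. The next lemma is the form of Poisson summation used by O'Dorney [19]. It also underlies the formulas of Cohen and Thorne [7].

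**Lemma (1.6)** *If $\sum_p\max|f_p-1_{\rm ur}|<\infty$, then*
$$\sum_{a\in\mathrm H^1(\mathbb Q,M_k)}\prod_vf_v(a)=\sum_{b\in\mathrm H^1(\mathbb Q,M_k)}\prod_vf_v^\vee(b),$$
*and both sides converge absolutely.*

*Proof.* The module $M_k$ is a direct summand of $R_{k/\mathbb Q}(\mu_2)$. So $\mathrm H^1(\mathbb Q,M_k)\subset k^\times/(k^\times)^2$ injects into the restricted product of the local groups. By Poitou–Tate duality [18, I.4.10], its image is discrete and is its own annihilator. It therefore has covolume one for the self-dual measure. This proves the lemma when $f_p=1_{\rm ur}$ for almost all $p$.

In general, write $f_p=1_{\rm ur}+g_p$ for $p\nmid2D_k$ and expand the product. Since $\max|g_p^\vee|\le4\max|g_p|$, both expansions converge absolutely by (1.5).

Q.E.D.

Let $S$ be a finite set of primes. For $b\in\mathrm H^1(\mathbb Q,M_k)$, let $r(b)$ be the product of the primes $p\notin S$, $p\nmid D_k$ at which $b$ is ramified.

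**Lemma (1.7)** *For $\epsilon>0$, the series $\sum_k\sum_b(D_k\,r(b))^{-1-\epsilon}$ converges.*

*Proof.* By (1.5), there are $O(h_k(D_kr)^{\epsilon/2})$ classes with $r(b)=r$. By (1.4), $\sum_kh_kD_k^{-1-\epsilon/2}\le24\sum_KD_K^{-1-\epsilon/2}$. This is finite by Theorem (1.2)(1).

Q.E.D.

## §2. The local theory

Let $E$ be an étale quartic $\mathbb Q_v$–algebra, $V_E\subset V^{\rm ss}_{\mathbb Q_v}$ its orbit, and $x\in V_E$. We give $G_{\mathbb Z_p}$ and $V_{\mathbb Z_p}$ volume one. For a Schwartz–Bruhat function $\Phi$ and $\Re w\ge1$, we put

(2.1) $$Z_v(\Phi,w,E)=\int_{G_{\mathbb Q_v}}\Phi(gx)|\Delta(gx)|_v^w\,dg=c_v|\mathrm{Aut}\,E|\int_{V_E}\Phi(x')|\Delta(x')|_v^{w-1}dx'.$$

Here $c_v>0$ is independent of $E$, and $c_p=1+O(p^{-1})$. To see this, pull back $dx'/\Delta(x')$ by $g\mapsto gx$. The result is an invariant form on $G$. It is independent of $x$, because $G$ is unimodular and $V^{\rm ss}$ is a single geometric orbit. For almost all $p$ it gives $G_{\mathbb Z_p}$ the volume $p^{-12}|G_{\mathbb F_p}|$.

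In the rest of this section $p>100$, and implied constants are absolute. Let $1_p$ be the characteristic function of $V_{\mathbb Z_p}$. For $x\in V_{\mathbb Z_p}$ with reduction $\bar x$, let $N(x)$ be the number of $\mathbb F_p$–points of $\mathrm{Zero}(\bar x)$.

**Lemma (2.2)** *Let $D_E=p^d$. The integral of $1+p^{-1/2}N(x)$ over the non-maximal elements of $V_E\cap V_{\mathbb Z_p}$ is $O(p^{-\max(2,\,d+1/2)})$.*

*Proof.* Note that $d\le3$. Consider first the $\bar x$ for which the two conics are proportional, or share a line, or are singular at a common point. These conditions define varieties of dimensions $7,8,8$. Also $N(x)\le2p+1$ unless $\bar x=0$. So these $x$ contribute $O(p^{-7/2})$.

For any other $x$, the scheme $\mathrm{Zero}(\bar x)$ is finite and curvilinear, and $N(x)\le4$. Let $j$ be its number of geometric points. Inertia has $4-d$ orbits on the generic fiber, and each orbit specializes to one point. So $j\le4-d$. If $x$ is not maximal, then also $j\le3$. Curvilinear subschemes of length four with $j$ points depend on $4+j$ parameters, and $\mathrm{Zero}(\bar x)$ determines $\bar x$ up to $\mathrm{GL}(2)$. Hence the relevant $\bar x$ have density $O(p^{-\max(1,d)})$.

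Fix such an $\bar x$, and a non-reduced closed point $P$ of $\mathrm{Zero}(\bar x)$ with maximal ideal $\mathfrak m$ in $\mathbb P^2_{\mathbb Z_p}$. Up to a scalar, exactly one combination $\alpha_1\bar x_1+\alpha_2\bar x_2$ over the residue field has zero differential at $P$. The scheme $\mathrm{Zero}(x)$ is regular at $P$ unless $\alpha_1x_1+\alpha_2x_2$ vanishes in $\mathfrak m/\mathfrak m^2$. Replacing $x$ by $x+px'$ changes this element by $p(\alpha_1x_1'+\alpha_2x_2')(P)$. So at most a proportion $p^{-1}$ of the lifts fail to be regular at $P$. There are at most two such points, so these $x$ contribute $O(p^{-1-\max(1,d)})$.

Q.E.D.

By Proposition (1.1)(2), the maximal elements contribute $D_E^{-w}$ to $Z_p(1_p,w,E)$. Also $|\Delta|_p\le D_E^{-1}$ on $V_E\cap V_{\mathbb Z_p}$, since $\Delta(x)$ is the discriminant of an order in $E$ [1]. Therefore

(2.3) $$Z_p(1_p,w,E)\ll D_E^{-\Re w},\qquad Z_p(1_p,w,E)=1+O(p^{-2})\ \text{ if }D_E=1.$$

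We now define the test function. It depends on $s$ and on two auxiliary variables $z,y$, where $\Re z\ge\frac25$. The variable $z$ carries the higher prime powers, and $y$ carries the sieve for maximality. Let $\varphi_p=\psi_p\theta_p$, where $\psi_p$ is supported on $V_{\mathbb Z_p}$ and

$$\psi_p(x)=1+(N(x)-1)p^{-s},\qquad
\theta_p(x)=\begin{cases}\dfrac{(1-p^{-2z})L_p(z,K_x)}{1+\lambda_1(K_x)p^{-z}}&x\text{ maximal},\\[2mm]1-p^{-y}&\text{otherwise.}\end{cases}$$

These functions depend only on $x$ modulo $p^2$. For maximal $x$ we have $N(x)-1=\lambda_1(K_x)$. So if $z=s$ and $y=0$, then $\varphi_p(x)$ equals $(1-p^{-2s})L_p(s,K_x)$ for maximal $x$ and vanishes elsewhere.

**Proposition (2.4)** *Let $\Re s\ge\frac12$, $\Re z\ge\frac25$, $\Re y\ge-\frac12$ and $\Re w\ge1$. Then $Z_p(\varphi_p,w,E)\ll D_E^{-\Re w}$. If $E$ is unramified with resolvent $k$, then*
$$Z_p(\varphi_p,w,E)=\big(1+\lambda_1(E)p^{-s}\big)\big(1+(\lambda_1(E)+\lambda_1(k))p^{-2z}\big)+O(p^{-6/5}).$$

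*Proof.* On non-maximal elements, $\varphi_p\ll p^{1/2}(1+p^{-1/2}N)$. By Lemma (2.2) they contribute $O(D_E^{-\Re w})$, and $O(p^{-3/2})$ if $E$ is unramified. The maximal elements contribute $D_E^{-w}$ times the value of $\varphi_p$ on them, which is bounded.

Let $\rho_3$ be the standard representation of $\mathfrak S_4$, and $\rho_2$ that of its quotient $\mathfrak S_3$. Then $\mathrm{Sym}^2\rho_3=1+\rho_3+\rho_2$. So for unramified $E$, the value of $\theta_p$ on maximal elements is $1+(\lambda_1(E)+\lambda_1(k))p^{-2z}+O(p^{-6/5})$.

Q.E.D.

We define the Fourier transform $\widehat\Phi$ on $V$ by the standard additive character and the form $[x,x']=\mathrm{tr}(x_1x_1'+x_2x_2')$. Then $\widehat{1_p}=1_p$. We put

$$s'=s+4w-2,\qquad w'=1-w.$$

**Proposition (2.5)** *Let $\Re s'\ge\frac12$, $1\le\Re w'\le2$ and $\Re z,\Re y\ge59$. Let $k$ be an étale cubic $\mathbb Q_p$–algebra, and define $f(a)=Z_p(\widehat\varphi_p,w',K_a)$ for $a\in\mathrm H^1(\mathbb Q_p,M_k)$. Then $f^\vee(b)\ll D_k^{-\Re w'}$. If $k$ is unramified, then*
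$$f^\vee(b)=1_{\rm ur}(b)\big(1+\lambda_1(K_b)p^{-s'}\big)+O(p^{-3/2}).$$
*The same holds for $1_p$ in place of $\varphi_p$, with the term in $p^{-s'}$ omitted.*

*Proof.* Let $I(a)=Z_p(1_p,w',K_a)$. We have $D_{K_a}\ge D_k$, and $D_{K_a}=p^2$ if $k$ is unramified and $a$ is ramified. So (2.3) gives $I\ll D_k^{-\Re w'}$, and $I=1_{\rm ur}+O(p^{-2})$ for unramified $k$. This proves the last statement.

Since $\Re s\ge\frac52$, the function $\psi_p$ is bounded and $\varphi_p-\psi_p=O(p^{-59})$. The Fourier transform of this difference is $O(p^{-59})$ and is supported on $p^{-2}V_{\mathbb Z_p}$. That set has volume $p^{24}$, and $|\Delta|_p\le p^{24}$ on it. So replacing $\varphi_p$ by $\psi_p$ changes $f$ by $O(p^{-11})$. This is negligible, because $D_k^{\Re w'}\le p^4$.

The function $N$ is the sum of the characteristic functions of $p^2+p+1$ lattices of index $p^2$, one for each point of $\mathbb P^2_{\mathbb F_p}$. Their duals are $G_{\mathbb Z_p}$–translates of

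$$\Lambda=\{x\mid (x_1)_{11},(x_2)_{11}\in p^{-1}\mathbb Z_p,\text{ all other entries in }\mathbb Z_p\}.$$

For $x\in\Lambda$, the form $F=pF_x$ is integral, and $|\Delta(x)|_p=p^4|\mathrm{disc}\,F|_p$. Let $\mathbb E$ denote the average over $\Lambda$, which has volume $p^2$. Since $-s+2+4(w'-1)=-s'$, (2.1) gives

(2.6) $$f(a)=(1-p^{-s})I(a)+c_p(1+p^{-1}+p^{-2})\,p^{-s'}J(a)+O(p^{-11}),$$
$$J(a)=|\mathrm{Aut}\,K_a|\ \mathbb E\big(1_{K_x\cong K_a}\,|\mathrm{disc}\,F|_p^{w'-1}\big).$$

Let $x_1',x_2'$ be the lower right $2\times2$ blocks of $x_1,x_2$. Modulo $p$ we have $F\equiv4lQ$, where

$$l=p\big((x_1)_{11}v_1+(x_2)_{11}v_2\big),\qquad Q=\det(v_1x_1'+v_2x_2').$$

The reductions of $l$ and $Q$ are independent, and $l$ is uniformly distributed. Each vanishes with probability $O(p^{-2})$. The form $Q$ has a repeated factor with probability $O(p^{-1})$. Given $Q\not\equiv0$, the form $l$ divides $Q$ with probability $O(p^{-1})$. So for $d=1,2$, the probability that $F\bmod p$ is zero or has at most $3-d$ distinct roots is $O(p^{-d})$. If $D_k=p^d$ and $K_x\cong K_a$, then this event occurs and $|\mathrm{disc}\,F|_p\le p^{-d}$. Hence $J\ll D_k^{-\Re w'}$, which is trivial for $d=0$. This proves the first assertion.

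With probability $1-O(p^{-1})$, $\mathrm{disc}\,F$ is a unit. We determine $K_x$ in this case. Applying an element of $\mathrm{GL}(2)_{\mathbb Z_p}$, we may assume that $l=v_1$. The other ten entries remain uniformly distributed. Let $T_1,T_2,T_3$ be the coordinates on $\mathbb P^2$. After completing the square, which changes nothing modulo $p$, we have

$$px_1\equiv T_1^2+p\,x_1'(T_2,T_3)\pmod{p^2}.$$

The condition on $\mathrm{disc}\,F$ says that, modulo $p$, the form $x_2'$ has distinct roots and $x_1'$ vanishes at neither. At such a root $P$ on the line $T_1=0$, the conic $x_2=0$ is smooth with local coordinate $T_1$. So $P$ contributes to $K_x$ the field obtained by adjoining $\sqrt{-p\,x_1'(P)}$ to the unramified extension with residue field $\mathbb F_p(P)$.

The roots of $x_2'$ are rational with probability $\frac12+O(p^{-1})$. Given $x_2'$, the values of $x_1'$ at its roots are uniformly distributed in $\mathbb F_p^2$ or $\mathbb F_{p^2}$. Let $E_1,E_2$ be the two ramified quadratic extensions of $\mathbb Q_p$. Up to $O(p^{-1})$, we get the following distribution.

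| $K_x$ | probability | order of $\mathrm{Aut}\,K_x$ |
|---|---|---|
| $E_1\times E_1$, $E_2\times E_2$ | $1/8$ each | $8$ |
| $E_1\times E_2$ | $1/4$ | $4$ |
| the two quartic fields with $e=f=2$ | $1/4$ each | $4$ |

These are exactly the algebras in which inertia acts by a double transposition. So if $k$ is unramified, then $J=1-1_{\rm ur}+O(p^{-1})$, and (2.6) becomes

$$f=1_{\rm ur}+p^{-s'}(1-1_{\rm ur})+O(p^{-3/2}).$$

The transform of the constant function $1$ equals $|\mathrm H^0(\mathbb Q_p,M_k)|$ at $b=0$ and vanishes elsewhere. It is thus the number of rational points of the torsor $b$. Therefore $(1-1_{\rm ur})^\vee(b)=1_{\rm ur}(b)\lambda_1(K_b)$.

Q.E.D.

## §3. The global theory

From now on we assume ERH. We say that $\mathfrak F$ *forces* $\mathfrak S_4$ if it requires one prime to have Frobenius a $4$–cycle and another to have Frobenius a $3$–cycle. Every étale algebra satisfying the local conditions is then an $\mathfrak S_4$–field. In this section $\mathfrak F$ is such a family, and implied constants may depend on it. We study

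$$\xi(s,w)=\sum_{K\in\mathfrak F}L(s,K)D_K^{-w}.$$

By (1.3), this series converges absolutely for $\Re s>\frac12$, $\Re w>1$.

For a Schwartz–Bruhat function $\Phi=\otimes\Phi_v$ on $V_{\mathbb A}$, Proposition (1.1) and the product formula give

$$Z(\Phi,w):=\int_{G_{\mathbb A}/G_{\mathbb Q}}|\chi(g)|^w\sum_{x\in V_{\mathbb Q}^{\rm ss}}\Phi(gx)\,dg=\sum_K\frac1{|\mathrm{Aut}\,K|}\prod_vZ_v(\Phi_v,w,K_v).$$

This converges absolutely for $\Re w>1$, by (2.3) and Theorem (1.2)(1). The following lemma, and our later choice of $\Phi_\infty$, are devices of Sato and Shintani [21].

**Lemma (3.1)** *If $\Phi_\infty$ and $\widehat\Phi_\infty$ vanish on $\{\Delta=0\}$, then $Z(\Phi,w)$ is entire, is bounded in vertical strips, and equals $Z(\widehat\Phi,1-w)$.*

*Proof.* Let $Z_+$ be the part of the integral with $|\chi(g)|\ge1$. It is entire and bounded in vertical strips. By Poisson summation,
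$$\sum_x\Phi(gx)=|\chi(g)|^{-1}\sum_x\widehat\Phi({}^tg^{-1}x),$$
and the terms with $\Delta(x)=0$ vanish on both sides. So both functions in question equal $Z_+(\Phi,w)+Z_+(\widehat\Phi,1-w)$.

Q.E.D.

Let $S$ consist of the primes below $100$ and those at which $\Sigma_p$ is restricted. For $p\notin S$ we take $\varphi_p$ as in §2. For $p\in S$ we put $\varphi_p(x)=(1-p^{-2z})L_p(z,K_x)$ if $x$ is maximal and $K_x\in\Sigma_p$, and $\varphi_p(x)=0$ otherwise.

Write $P=(s,z,y,w)$. Given $\Phi_\infty\in C_c^\infty(V_{E_\infty})$, we put $\varphi_\infty=\Phi_\infty$ and $f_v(a)=Z_v(\widehat\varphi_v,1-w,K_a)$, and define

$$\Xi(P)=\sum_{K\in\mathfrak F}\prod_pZ_p(\varphi_p,w,K_p),\qquad
\Xi^*(P)=\sum_k\frac1{n_k}\sum_{b\in\mathrm H^1(\mathbb Q,M_k)}\prod_vf_v^\vee(b).$$

Let $\|\Phi_\infty\|=\int|\widehat\Phi_\infty|(1+|\Delta|)\,dx$. For $m>\max S$, let

$$\Phi^{(m)}=\Phi_\infty\otimes\bigotimes_{p\le m}\varphi_p\otimes\bigotimes_{p>m}1_p.$$

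**Proposition (3.2)** *Let $0<\epsilon<\frac1{10}$.*

(1) *If $\Re s,\Re z,\Re y\ge2$ and $1+\epsilon\le\Re w\le2$, then $Z(\Phi^{(m)},w)$ converges boundedly to $Z_\infty(\Phi_\infty,w,E_\infty)\,\Xi(P)$ as $m\to\infty$. The function $\Xi$ extends holomorphically to*
$$\Re s>\tfrac12,\quad\Re z>\tfrac25,\quad\Re y>-\tfrac12,\quad\Re w>1.$$
*There it is $O_\epsilon(1+|s|+|z|)$ if $\Re s\ge\frac12+\epsilon$ and $\Re w\ge1+\epsilon$. Moreover $\xi(s,w)=\zeta(2s)\,\Xi(s,s,0,w)$.*

(2) *Let $\Re w=-\epsilon$ and $\Re z,\Re y>59$. If $\Re s'\ge2$, then $Z(\widehat{\Phi^{(m)}},1-w)$ converges boundedly to $\Xi^*(P)$. The function $(s'-1)^3\,\Xi^*(P)$ extends holomorphically in $(s,z,y)$ to $\Re s'>\frac12+\epsilon$, where it is $O_\epsilon(\|\Phi_\infty\|(1+|s'|)^4)$.*

*Proof.* (1) Only fields in $\mathfrak F$ contribute to $Z(\Phi^{(m)},w)$, and they have no non-trivial automorphisms. The first assertion follows from (2.3), Proposition (2.4) and dominated convergence. Let $k$ be the resolvent of $K$, which is a cubic field with $D_k\le D_K$. Write

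$$\prod_pZ_p(\varphi_p,w,K_p)=D_K^{-w}L(s,K)L(2z,K)L(2z,k)\prod_pU_p.$$

By Proposition (2.4), if $\Re s\ge\frac12+\epsilon$, then each $U_p$ is holomorphic and $O(1)$, and $U_p=1+O(p^{-1-2\epsilon})$ for $p\nmid D_K$. So $\prod U_p\ll D_K^\eta$ for any $\eta>0$. The continuation and the bound now follow from (1.3) and Theorem (1.2)(1). The last identity holds for $\Re s>1$ by the choice of $\varphi_p$, and hence everywhere.

(2) Apply (1.4) and Lemma (1.6) to $Z(\widehat{\Phi^{(m)}},1-w)$. The hypothesis of the lemma holds by (2.3). We obtain the series $\Xi^*$, with $1_p$ in place of $\varphi_p$ for $p>m$. The factors at $p\in S$ are $O(1)$, and the factor at infinity is $O(\|\Phi_\infty\|)$. So by Proposition (2.5), if $\Re s'\ge2$, the term indexed by $(k,b)$ is

(3.3) $$\ll_\eta\|\Phi_\infty\|\,D_k^{-1-\epsilon+\eta}\,r(b)^{-3/2+\eta},$$

uniformly in $m$. For small $\eta$ this is summable by Lemma (1.7), which proves the first assertion. Next write

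$$\prod_vf_v^\vee(b)=L(s',K_b)\cdot f_\infty^\vee(b)\prod_p\frac{f_p^\vee(b)}{L_p(s',(K_b)_p)}.$$

For $\Re s'>\frac12+\epsilon$, the quotient at $p\nmid D_kr(b)$ is $1+O(p^{-1-2\epsilon})$ by Proposition (2.5). So the cofactor of $L(s',K_b)$ is holomorphic and again satisfies (3.3). Since $D_{K_b}\ll(D_kr(b))^3$, we conclude by (1.3) and Lemma (1.7).

Q.E.D.

We now interpolate between these two regions. This is the convexity principle for multiple Dirichlet series [10], which we carry out with Cauchy's formula.

**Theorem (3.4)** *The function $\xi(s,w)-R(s)/(w-1)$ extends holomorphically to the domain*
$$\Re s>\tfrac12,\qquad\Re w>0.999,\qquad\Re(s+2w)>\tfrac52.$$
*When $(\Re s,\Re w)$ stays in a compact subset of this range, $(w-1)^4\xi(s,w)$ is bounded by a polynomial in $|s|+|w|$.*

*Proof.* Fix $0<\epsilon<1/2000$. Let $\Omega_\epsilon$ be the convex set of $P=(s,z,y,w)$ such that $\frac12<\Re w<1+\frac\epsilon2$ and

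$$\Re(s+2w)>\tfrac52+3\epsilon,\quad\Re(z+60w)>60.4+60\epsilon,\quad\Re(y+60w)>59.5+60\epsilon.$$

Through $P$ we draw the complex line

$$P(u)=\big(s+2(w-u),\ z+60(w-u),\ y+60(w-u),\ u\big).$$

The value of $s'$ at $P(u)$ is $s'(u)=s+2w+2u-2$. If $P\in\Omega_\epsilon$, then the bound in Proposition (3.2)(1) applies to $P(u)$ for $\Re u=1+\epsilon$, and the bound in Proposition (3.2)(2) applies for $\Re u=-\epsilon$.

Fix a non-zero $\Phi_1\ge0$ in $C_c^\infty(V_{E_\infty})$, and put

$$\Phi_\infty=\Delta(\partial)\big(\Phi_1|\Delta|^{-w}\big).$$

This function does not depend on $u$. It satisfies the hypothesis of Lemma (3.1), since $\widehat\Phi_\infty$ is divisible by $\Delta$. It is holomorphic in $w$, and its Schwartz seminorms grow polynomially in $|w|$ on $\Omega_\epsilon$. The $b$–function of $(G,V)$ is given in [16]. Integrating by parts, we find that $Z_\infty(\Phi_\infty,w,E_\infty)=B(w)$, where $B(w)$ is a non-zero constant times

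$$\Big[(w-1)^2(w-\tfrac56)(w-\tfrac76)(w-\tfrac34)(w-\tfrac54)\Big]^2.$$

Let $\kappa(u)=e^{(u-w)^2}(s'(u)-1)^3/(2\pi i(u-w))$. We claim that for $P\in\Omega_\epsilon$ with $\Re w>1$,

(3.5) $$(s+4w-3)^3B(w)\,\Xi(P)=\int_{\Re u=1+\epsilon}\kappa(u)Z_\infty(\Phi_\infty,u,E_\infty)\,\Xi(P(u))\,du-\int_{\Re u=-\epsilon}\kappa(u)\,\Xi^*(P(u))\,du.$$

Suppose first that $\Re s,\Re z,\Re y\ge100$. Form $\Phi^{(m)}$ with the parameters $P(u)$ at the finite places. It is a finite combination of fixed functions, with coefficients that are bounded and holomorphic in $-\epsilon\le\Re u\le1+\epsilon$. By Lemma (3.1), we may apply Cauchy's formula to $\kappa(u)Z(\Phi^{(m)},u)$ in this strip, and use the functional equation on its left edge. Letting $m\to\infty$ and using Proposition (3.2), we get (3.5).

By Proposition (3.2) again, the right side of (3.5) is holomorphic and of polynomial growth on all of $\Omega_\epsilon$. So the claim follows by analytic continuation, and (3.5) continues its left side to $\Omega_\epsilon$.

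If $0.999<\Re w<1+\frac\epsilon2$ and $\Re(s+2w)>\frac52+3\epsilon$, then $(s,s,0,w)\in\Omega_\epsilon$. In this range $s+4w-3$ and $B(w)/(w-1)^4$ are bounded away from zero, and $\zeta(2s)$ is bounded. As $\epsilon$ varies, these sets and the region of absolute convergence cover the domain in the theorem. So $(w-1)^4\xi(s,w)$ is holomorphic there, with the stated growth.

It remains to find the principal part at $w=1$. If $\Re s>1$, then $L(s,K)$ is approximated by finite Euler products, uniformly in $K$. So Theorem (1.2)(2) gives
$$\sum_{K\in\mathfrak F,\ D_K\le X}L(s,K)=R(s)X+o(X).$$
Hence $(w-1)\xi(s,w)\to R(s)$ as $w\to1^+$, and the principal part is $R(s)/(w-1)$. The Laurent coefficients at $w=1$ are holomorphic in $\Re s>\frac12$, so the same is true for all such $s$.

Q.E.D.

## §4. The critical line

In this section we adapt Harper's refinement [12] of Soundararajan's method [25], using truncated exponentials as in [20]. We cannot afford to lose even a factor $(\log X)^\epsilon$. Put

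$$H_X(t)=\frac{(1+|t|)^2\log X}{(1+|t|\log X)^{3/4}}.$$

For $X\ge e$ we have $H_X(t)\ge(1+|t|)^{5/4}$. The letter $C$ denotes absolute constants.

**Proposition (4.1)** *Let $Y\ge e^{2000}$, and let $\mathfrak B$ be a condition on the types of the primes $p\le Y$, with probability $\beta$ in the model. If $X$ is large in terms of $Y$ and $|t|\le X$, then*
$$\sum_{D_K\le X,\ K\text{ satisfies }\mathfrak B}|L(\tfrac12+it,K)|\le C\beta e^{11\sqrt Y}XH_X(t)+O_Y(X^{0.999}),$$
*where $K$ runs through $\mathfrak S_4$–fields. In particular, the sum over all $\mathfrak S_4$–fields with $D_K\le X$ is $O(XH_X(t))$ for all real $t$.*

*Proof.* The function $L(s,K)$ is the $L$–function of a non-trivial quadratic character of the resolvent field. So it is entire, and it satisfies the Riemann hypothesis by ERH. For $|t|>X$, the last assertion follows from the convexity bound. So let $|t|\le X$.

Let $\varrho_x(n)=n^{-1/\log x}\log(x/n)/\log x$. For $e^2\le x\le X$, [5, Theorem 2.1] with $\lambda=1$ gives

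$$\log|L(\tfrac12+it,K)|\le\Re\sum_{p^j\le x}\frac{\lambda_j(K_p)\varrho_x(p^j)}{j\,p^{j(1/2+it)}}+\frac{4\log X}{\log x}+O(1).$$

For $p\le x$, put $W_p(x)=5p^{-1/2}$ if $p$ is ramified, and otherwise

$$W_p(x)=\frac{\lambda_1(K_p)\varrho_x(p)\cos(t\log p)}{\sqrt p}+\frac{\lambda_2(K_p)\cos(2t\log p)}{2p}.$$

This depends only on the type of $p$, and $|W_p(x)|\le5p^{-1/2}$. The terms with $j\ge3$ contribute $O(1)$. So does replacing $\varrho_x(p^2)$ by $1$ and extending the terms with $j=2$ to $p\le x$. Estimating the primes $p\le Y$ trivially, we get

(4.2) $$|L(\tfrac12+it,K)|\ll\exp\Big(10\sqrt Y+\frac{4\log X}{\log x}+\sum_{Y<p\le x}W_p(x)\Big).$$

Let $\mathbb E$ denote expectation in the model. The averages of $\lambda_1,\lambda_1^2,\lambda_2$ over $\mathfrak S_4$ are $0,1,1$. So $\mathbb EW_p(x)=O(p^{-1})$, and

$$\log\mathbb Ee^{W_p(x)}\le\frac{1+3\cos(2t\log p)}{4p}+O(p^{-3/2}).$$

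We have $\sum_{p\le x}p^{-1}\cos(2t\log p)=\log|\zeta(1+\frac1{\log x}+2it)|+O(1)$. This value of $\zeta$ is $O(\min(\log x,|t|^{-1})+\log(2+|t|))$. Therefore

(4.3) $$\prod_{Y<p\le x}\mathbb Ee^{W_p(x)}\ll e^{\sqrt Y}H_X(t).$$

Let $\tau>0$ be a small absolute constant. For $0\le i\le J$ put $\tau_i=2^{i-J}\tau$ and $x_i=X^{\tau_i}$, where $J$ is chosen so that $\sqrt Y<x_0\le Y$. For $1\le i\le j\le J$, put

$$\ell_i=2\lceil\tau_i^{-3/4}\rceil,\qquad n_i=\Big\lfloor\frac1{1000\tau_i}\Big\rfloor,\qquad S_{ij}=\sum_{\max(Y,x_{i-1})<p\le x_i}W_p(x_j).$$

The sum of $1/p$ over each of these ranges is $O(1)$. So Hoeffding's inequality gives $\mathbb ES_{ij}^{2n}\le(Cn)^n$ for all $n\ge1$, and Jensen's inequality gives $\mathbb Ee^{S_{ij}}\ge e^{-C}$.

Let $e_\ell(u)=\sum_{n\le\ell}u^n/n!$ with $\ell$ even. For all real $u$ we have $0<e_\ell(u)\le e^u+u^\ell/\ell!$. If $|u|\le\ell/10$, Taylor's formula gives $e^u\le(1-e^{-\ell})^{-1}e_\ell(u)$. If $\tau$ is small enough, the moment bounds imply

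(4.4) $$\mathbb E\,e_{\ell_i}(S_{ij})\le(1+e^{-\ell_i})\,\mathbb Ee^{S_{ij}},\qquad\mathbb E\Big(\frac{10S_{ij}}{\ell_i}\Big)^{2n_i}\le(C\tau_i^{1/2})^{n_i}\le e^{-10/\tau_i}.$$

Call $i$ *good* for $K$ if $|S_{ij}|\le\ell_i/10$ for all $j\ge i$. Let $j\ge0$ be the largest index such that $1,\dots,j$ are all good, and apply (4.2) with $x=x_j$. Since $\sum e^{-\ell_i}=O(1)$, we obtain for every $K$

$$|L(\tfrac12+it,K)|\ll e^{10\sqrt Y}\sum_{j=0}^Je^{4/\tau_j}Q_j,\qquad
Q_j=\prod_{i=1}^je_{\ell_i}(S_{ij})\cdot\sum_{m=j+1}^J\Big(\frac{10S_{j+1,m}}{\ell_{j+1}}\Big)^{2n_{j+1}}.$$

Here the sum over $m$ is replaced by $1$ when $j=J$. Each $Q_j$ is non-negative and depends only on types, so we may sum it over all non-dihedral quartic fields satisfying $\mathfrak B$.

For small $\tau$ we have $\sum_i\tau_i\ell_i+\frac2{1000}\le\frac1{100}$. So $Q_j$ expands into at most $JX^{1/100}$ products of the $W_p$. Each of these is bounded by $1$, and involves primes whose product is at most $X^{1/100}$. There are at most $X^{1/100}$ ways to assign types to those primes. Since $\frac{23}{24}+\frac3{100}<0.99$, Theorem (1.2)(3) gives

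$$\sum_{D_K\le X,\ K\text{ satisfies }\mathfrak B}Q_j\le c\beta X\,\mathbb EQ_j+O_Y(X^{0.99}).$$

We have $e^{4/\tau_j}\le X^{0.004}$ and $J\ll\log\log X$, so the error terms total $O_Y(X^{0.999})$.

By independence, (4.3) and (4.4), we have $\mathbb EQ_J\ll e^{\sqrt Y}H_X(t)$ and

$$\mathbb EQ_j\ll(J-j)e^{-5/\tau_j}e^{\sqrt Y}H_X(t)\qquad(j<J).$$

Since $1/\tau_j=2^{J-j}/\tau$, we have $e^{4/\tau}+\sum_{j<J}(J-j)e^{-1/\tau_j}=O(1)$, and the proposition follows.

Q.E.D.

## §5. The central point

Let $(r_1,r_2)$ be the signature of $E_\infty$. Let $\gamma(\alpha)$ be the constant multiple of $\Gamma_{\mathbb R}(\frac12+\alpha)^{r_1+r_2-1}\Gamma_{\mathbb R}(\frac32+\alpha)^{r_2}$ with $\gamma(0)=1$. For $K\in\mathfrak F$, the functional equations of $\zeta_K$ and $\zeta$ show that

$$\mathcal L_K(\alpha)=D_K^{\alpha/2}\gamma(\alpha)L(\tfrac12+\alpha,K)$$

is an even entire function. For $\Psi\in C_c^\infty(0,\infty)$, with Mellin transform $\widetilde\Psi$, we put

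$$\mathcal M_X(\alpha)=\frac1X\sum_{K\in\mathfrak F}\mathcal L_K(\alpha)\Psi(D_K/X).$$

**Proposition (5.1)** *If $\mathfrak F$ forces $\mathfrak S_4$, then, locally uniformly in $u\in\mathbb C$,*
$$\lim_{X\to\infty}\frac1{\log X}\,\mathcal M_X\Big(\frac u{\log X}\Big)=A_{\mathfrak F}(\tfrac12)\,\widetilde\Psi(1)\,\frac{\sinh(u/2)}u.$$

*Proof.* Let $\delta=1/1000$, and put

$$m_X(\alpha)=\gamma(\alpha)R(\tfrac12+\alpha)\widetilde\Psi(1+\tfrac\alpha2)X^{\alpha/2},\qquad
\mathcal E_X(\alpha)=\mathcal M_X(\alpha)-m_X(\alpha)-m_X(-\alpha).$$

We can write $m_X(\alpha)=g(\alpha)X^{\alpha/2}/\alpha$, where $g$ is holomorphic and rapidly decreasing in $|\Re\alpha|\le\delta$, and $g(0)=\frac12A_{\mathfrak F}(\frac12)\widetilde\Psi(1)$. So $\mathcal E_X$ is even, holomorphic and rapidly decreasing in this strip. The two terms $m_X(\pm\alpha)$ produce the stated limit. It therefore suffices to show that

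$$\mathcal G_X(u)=\mathcal E_X(u/\log X)/\log X$$

tends to zero locally uniformly.

First let $\Re\alpha=\delta$. By Mellin inversion,

$$\mathcal M_X(\alpha)=\frac{\gamma(\alpha)}{2\pi i}\int_{\Re w=2}\xi(\tfrac12+\alpha,w)\,\widetilde\Psi(w+\tfrac\alpha2)\,X^{w-1+\alpha/2}\,dw.$$

By Theorem (3.4), we may move the contour to $\Re w=1-\frac\delta2+\frac{\epsilon\delta}2$ for any $0<\epsilon<1$. The residue at $w=1$ is $m_X(\alpha)$. Since $\gamma$ decreases exponentially, we obtain

(5.2) $$\mathcal E_X(\alpha)\ll_\epsilon X^{\epsilon\delta/2}(1+|\alpha|)^{-1}\qquad(\Re\alpha=\delta).$$

Next let $\alpha=it$. Then $m_X(it)+m_X(-it)\ll\min(\log X,|t|^{-1})$. Together with Proposition (4.1), this gives

(5.3) $$\mathcal E_X(it)\ll(1+|t|\log X)^{-3/4}\log X.$$

Consider the bounded holomorphic function $(1+u)^{3/4}e^{-\epsilon u}\mathcal G_X(u)$ in the strip $0\le\Re u\le\delta\log X$. By (5.3), it is bounded on the left edge by a constant $C_0$ which is independent of $X$ and $\epsilon$. By (5.2), it is bounded by $C_0$ on the right edge once $X$ is large in terms of $\epsilon$. So by the Phragmén–Lindelöf principle,

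$$|\mathcal G_X(u)|\le C_0\,|1+u|^{-3/4}e^{\epsilon\Re u}\qquad(0\le\Re u\le\delta\log X,\ X\ge X_0(\epsilon)).$$

Since $\mathcal G_X$ is even, Montel's theorem shows that every sequence $X\to\infty$ has a subsequence along which $\mathcal G_X$ converges locally uniformly to an even entire function $\mathcal G$. As $\epsilon$ is arbitrary, $|\mathcal G(u)|\le C_0|1+u|^{-3/4}$ for $\Re u\ge0$. So $\mathcal G$ tends to zero at infinity, and $\mathcal G=0$ by Liouville's theorem.

Q.E.D.

Multiplying the next formula by $\zeta(\frac12)$ gives the theorem of the introduction.

**Theorem (5.4)** *Assume* ERH. *For every family $\mathfrak F$,*
$$\sum_{K\in\mathfrak F,\ D_K\le X}L(\tfrac12,K)\sim\tfrac12A_{\mathfrak F}(\tfrac12)\,X\log X.$$

*Proof.* The function $L(s,K)$ is positive for real $s>1$ and has no zero or pole for $s>\frac12$. So $L(\frac12,K)\ge0$.

Suppose that $\mathfrak F$ forces $\mathfrak S_4$. Apply Proposition (5.1) with $u=0$ to smooth majorants and minorants of the characteristic function of $(\frac12,1]$. We find that the sum over $X/2<D_K\le X$ is asymptotic to $\frac14A_{\mathfrak F}(\frac12)X\log X$. Summing over dyadic intervals proves the theorem in this case.

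In general, take $Y$ large and divide $\mathfrak F$ into finitely many families $\mathfrak F_\nu$ according to the algebras $K_p$ for $p\le Y$. Then $A_{\mathfrak F}=\sum_\nu A_{\mathfrak F_\nu}$. If $\mathfrak F_\nu$ does not force $\mathfrak S_4$, its members satisfy the following condition $\mathfrak B$: either no $p\le Y$ has Frobenius a $4$–cycle, or no $p\le Y$ has Frobenius a $3$–cycle. Each of these two types has probability at least $\frac1{10}$ at every prime. So $\beta\le2(9/10)^{\pi(Y)}$, and $\beta e^{11\sqrt Y}\to0$ as $Y\to\infty$.

By Proposition (4.1), these families contribute at most $(C\beta e^{11\sqrt Y}+o(1))X\log X$ to the sum. The sum of their constants $A_{\mathfrak F_\nu}(\frac12)$ is also $O(\beta e^{11\sqrt Y})$. This is because $L_p(\frac12,E)\le(1-p^{-1/2})^{-3}$, and the model is obtained by normalizing the masses $(D_E|\mathrm{Aut}\,E|)^{-1}$. We apply the first case to the other $\mathfrak F_\nu$, let $X\to\infty$, and then let $Y\to\infty$.

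Q.E.D.

Comparing a family with a subfamily gives the following.

**Corollary (5.5)** *Assume* ERH. *If the fields in $\mathfrak F$ are counted with the weight $|\zeta_K(\frac12)|$, then their completions at any finite set of primes are asymptotically independent. The density of those with $K_p\cong E\in\Sigma_p$ is proportional to $L_p(\frac12,E)/(D_E|\mathrm{Aut}\,E|)$.*

## §6. Interpretation of the result

In [15] the weight of an orbit is the volume attached to its stabilizer. In the quartic case the stabilizer is finite, and we put the weight into the test function instead. Proposition (2.5) shows that this weight survives the Fourier transform. The transform on $V$ turns a point of $\mathrm{Zero}(x)$ modulo $p$ into ramification by a double transposition. Duality for the Klein four-group then turns this ramification back into a point, of a different quartic algebra with the same resolvent.

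Theorem (3.4) also gives the smoothed mean value of $L(s,K)$, with a power saving, at every $s$ with $\Re s>\frac12$, in any family that forces $\mathfrak S_4$. At $s=1$ this is a density theorem for the class number times the regulator. At the center we obtain only the leading term. The recipe of [8] predicts a second term of order $X$, which our argument does not detect.

We end with a heuristic remark, which is not used above. In the spaces for degrees $3,4,5$, the Fourier transform of the number of roots is essentially supported on the cone of highest weight vectors, of dimension $m=2,4,10$. One therefore expects the reflection $(s,w)\mapsto(s+m(w-\frac12),1-w)$. Together with the functional equation in $s$, it generates a group which is finite for $m=2$, affine for $m=4$, and indefinite for $m=10$. The analogue of (5.2) would have $X^{(1/2-2/m)\delta+\epsilon}$ on the right. This is a power saving for cubic fields and a power loss for quintic fields. Quartic fields lie exactly on the boundary, and the quintic case will need a further idea.
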